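\documentclass[reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{de}{Definition}[section]
\newtheorem{lem}[de]{Lemma}
\newtheorem{prop}[de]{Proposition}
\newtheorem{cor}[de]{Corollary}
\newtheorem{thm}[de]{Theorem}
\theoremstyle{definition}
\newtheorem{rem}[de]{Remark}
\numberwithin{equation}{section}

\newcommand{\imu}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\sT}{\mathsf{T}}
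\newcommand{\one}{\mathbf{1}}
\newcommand{\om}{\omega}
\newcommand{\ph}{\varphi}

\begin{document}
\title[Almost sure scattering for the 4D cubic NLW]{Almost sure scattering for the energy-critical cubic wave equation via an interaction Morawetz estimate}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Nonlinear wave equation, random initial data, almost sure scattering, interaction Morawetz estimate}

\begin{abstract}
We study the defocusing cubic wave equation on $\R^4$ with random non-radial data in $H^s(\R^4)\times H^{s-1}(\R^4)$. For a randomization in frequency space, physical space, and the angular variable, Spitz proved almost sure scattering if $s>\frac56$. We extend this theorem to the whole range $s\geq0$. For the Wiener randomization alone, we prove almost sure scattering if $s>\frac9{16}$ and show that it can fail almost surely if $s<\frac13$. The main tool is an interaction Morawetz estimate on null hyperplanes, which bounds the scattering norm by a power of the energy.
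\end{abstract}

\maketitle

\section{Introduction and main results}
\label{sec:Intro}

This article is concerned with the Cauchy problem
\begin{equation}
\label{eq:NLW}
\begin{aligned}
-\partial_t^2u+\Delta u&=u^3\qquad\text{on }\R\times\R^4,\\
(u(0),\partial_tu(0))&=(f_0,f_1)
\end{aligned}
\end{equation}
for real-valued $(f_0,f_1)\in H^s(\R^4)\times H^{s-1}(\R^4)$. The equation is defocusing and energy-critical: its scaling $u\mapsto\lambda u(\lambda t,\lambda x)$ preserves the conserved energy
\[
E(u(t))=\int_{\R^4}\frac12|\nabla_{t,x}u(t)|^2+\frac14u^4(t)\dd x.
\]
Data in $\dot H^1\times L^2$ give rise to global solutions which belong to $L^3_tL^6_x$ and scatter, see~\cite{SS1994,BG1999} and the references there. For $s<1$ the problem is ill-posed~\cite{CCT2003}. Our aim is to determine how far below the energy space scattering persists for random data.

\subsection{Randomization}

The probabilistic approach to supercritical problems goes back to~\cite{B1996,BT2008}. On Euclidean space the standard procedure is the Wiener randomization of~\cite{BOP2015,LM2014}. For this randomization, Pocovnicu~\cite{P2017} proved that solutions of~\eqref{eq:NLW} are almost surely global if $s>0$. Dodson, L\"uhrmann, and Mendelson obtained almost sure scattering for radial $(f_0,f_1)$, first for $s>\frac12$ in~\cite{DLM2020} and then for $s>0$ in~\cite{DLM2019}. In~\cite{DLM2020} they name the case of Wiener randomized non-radial data as their ultimate goal.

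The known results for non-radial data use additional randomness. Bringmann~\cite{Br2021} also randomized in physical space and proved almost sure scattering for $s>\frac{11}{12}$. Spitz~\cite{Sp2022} further added the angular randomization of~\cite{BK2021} and reached $s>\frac56$. To our knowledge this is the lowest threshold so far, and almost sure scattering for the Wiener randomization of general data has not been known for any $s<1$. For related results on the Schr\"odinger equation we refer to~\cite{KMV2019,DLM2019,SSW2021}.

\subsection{The decompositions}

Fix an even, non-negative $\psi\in C_c^\infty(\R^4)$ with support in $[-\frac34,\frac34]^4$ and $\sum_{j\in\Z^4}\psi(\cdot-j)=1$. Then $\psi=1$ on $[-\frac14,\frac14]^4$. For $i,j\in\Z^4$ we set $\ph_i=\psi(\cdot-i)$ and let $\Pi_j$ be the Fourier multiplier with symbol $\psi(\xi-j)$. The usual Littlewood--Paley projectors with radial symbols are denoted by $P_M$, $P_{\leq M}$, and $P_{>M}$ for $M\in2^\Z$.

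We also fix a \emph{good frame}, i.e.\ an orthonormal basis $(b_{k,l})$ of $L^2(S^3)$, where $b_{k,l}$ is a real spherical harmonic of degree $k$, such that
\begin{equation}
\label{eq:GoodFrame}
\sup_{k,l}\|b_{k,l}\|_{L^q(S^3)}<\infty\qquad\text{for every }q<\infty.
\end{equation}
Such bases exist by~\cite{BL2013}, see also~\cite{BK2021}. Expanding on each sphere, we write
\[
P_M(\ph_if)=\sum_{k,l}f^M_{i,k,l},\qquad
f^M_{i,k,l}(r\theta)=\big\langle P_M(\ph_if)(r\,\cdot),b_{k,l}\big\rangle_{L^2(S^3)}\,b_{k,l}(\theta).
\]

\subsection{Definition of the randomizations}

For $f\in H^s(\R^4)$, the randomization from~\cite{Sp2022} and the Wiener randomization are given by
\begin{align}
f^\om&=\sum_{M\in2^\Z}\sum_{i,j\in\Z^4}\sum_{k,l}X^M_{i,j,k,l}(\om)\,\Pi_jf^M_{i,k,l},\label{eq:RandFull}\\
\tilde f^\om&=\sum_{j\in\Z^4}X_j(\om)\,\Pi_jf,\label{eq:RandWiener}
\end{align}
respectively, with convergence in $L^2(\Omega,H^s)$. In both cases we make the following assumptions on the coefficients. Replacing $j$ by $-j$ conjugates the coefficient, so that real functions remain real. Writing $\Z^4=\cI\,\dot\cup\,\{0\}\,\dot\cup\,(-\cI)$, the real and imaginary parts of the coefficients with $j\in\cI\cup\{0\}$ are independent. Each such part $X$ has mean zero and satisfies $\EE e^{\gamma X}\leq e^{c\gamma^2}$ for all $\gamma\in\R$, with a uniform constant $c$. The families used for $f_0$ and $f_1$ may or may not coincide.

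\subsection{Main results}

Let $S(t)(u_0,u_1)=\cos(t|\nabla|)u_0+|\nabla|^{-1}\sin(t|\nabla|)u_1$. Solutions of~\eqref{eq:NLW} with data $(u_0,u_1)$ on an interval $I$ are sought in the class
\begin{equation}
\label{eq:Class}
u=S(t)(u_0,u_1)+v,\qquad(v,\partial_tv)\in C(I,\dot H^1\times L^2),\quad v\in L^3_{\mathrm{loc}}(I,L^6).
\end{equation}
As in~\cite{DLM2020,Br2021,Sp2022}, we say that $u$ \emph{scatters} as $t\to\pm\infty$ if there are $(v_0^\pm,v_1^\pm)\in\dot H^1\times L^2$ with
\begin{equation}
\label{eq:Scattering}
\lim_{t\to\pm\infty}\big\|\nabla_{t,x}\big(u(t)-S(t)(u_0+v_0^\pm,u_1+v_1^\pm)\big)\big\|_{L^2}=0.
\end{equation}
Our first result replaces the condition $s>\frac56$ in the main theorem of~\cite{Sp2022} by $s\geq0$.

\begin{thm}
\label{thm:Full}
Let $0\leq s<1$ and $(f_0,f_1)\in H^s(\R^4)\times H^{s-1}(\R^4)$. For almost every $\om$, equation~\eqref{eq:NLW} with the data $(f_0^\om,f_1^\om)$ from~\eqref{eq:RandFull} has a unique global solution in the class~\eqref{eq:Class}. It satisfies $v\in L^3(\R,L^6)$ and scatters in both time directions.
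\end{thm}

The second result dispenses with the randomization in physical space and in the angular variable, at a regularity which is still below those of~\cite{Br2021,Sp2022}.

\begin{thm}
\label{thm:Wiener}
Let $\frac9{16}<s<1$ and $(f_0,f_1)\in H^s(\R^4)\times H^{s-1}(\R^4)$. Then the conclusion of Theorem~\ref{thm:Full} holds for the Wiener randomized data $(\tilde f_0^\om,\tilde f_1^\om)$ from~\eqref{eq:RandWiener}.
\end{thm}

In view of~\cite{P2017,DLM2019}, one might expect Theorem~\ref{thm:Wiener} to hold for all $s>0$. This is false.

\begin{thm}
\label{thm:Failure}
Assume that $\inf_j\EE|X_j|^2>0$. There is $f_0\in\bigcap_{s<1/3}H^s(\R^4)$ such that, for almost every $\om$, the global solution of~\eqref{eq:NLW} with data $(\tilde f_0^\om,0)$ does not scatter in the sense of~\eqref{eq:Scattering}.
\end{thm}

\begin{rem}
\label{rem:Main}
\begin{enumerate}
\item The randomization~\eqref{eq:RandFull} does not improve Sobolev regularity in general, see~\cite[Remark~1.1]{Sp2022}. For $s<0$ the free evolution is thus in general only a distribution, whose cube is not defined. In this sense Theorem~\ref{thm:Full} covers the whole range of the unrenormalized equation.
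\item In~\cite{Sp2022} the independence of the coefficients is only stated for each fixed $M$. This weaker assumption suffices for Theorem~\ref{thm:Full} whenever $s>0$, see Remark~\ref{rem:Independence}.
\item The proof of Theorem~\ref{thm:Wiener} only uses that the randomized pieces have Fourier support in unit-scale cubes and square-summable Sobolev norms. It therefore also covers the microlocal randomization of~\cite{Br2021}.
\item For the Wiener randomization we leave the range $\frac13\leq s\leq\frac9{16}$ open. We do not expect $\frac9{16}$ to be optimal.
\end{enumerate}
\end{rem}

As usual, we subtract the high frequency part $F$ of the free evolution and study the forced equation
\begin{equation}
\label{eq:Forced}
-\partial_t^2v+\Delta v=(v+F)^3,\qquad(v(0),\partial_tv(0))\in\dot H^1\times L^2.
\end{equation}
The task is to bound the energy of $v$, whose increment is essentially $\iint Fv^2\partial_tv$. This is done in~\cite{Sp2022} by proving $F\in L^1_tL^\infty_x$, in~\cite{DLM2020,DLM2019} by the classical Morawetz estimate, and in~\cite{Br2020,Br2021} with the help of the flux through light cones.

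Our main new tool is Proposition~\ref{prop:Morawetz}. We integrate the local conservation laws along parallel light rays. The result has the form of the mass and momentum laws of a Schr\"odinger equation in the three transversal variables, with a null coordinate as time. This Galilean structure is familiar from light-front dynamics in physics. It allows us to adapt the interaction Morawetz argument of~\cite{CKSTT2004}. For finite energy solutions of~\eqref{eq:NLW} we obtain in particular
\begin{equation}
\label{eq:L5Intro}
\|u\|_{L^5(\R\times\R^4)}\lesssim E(u)^{\frac12},
\end{equation}
just as for free waves. Interaction functionals on slices of constant time were used for the quintic wave equation on $\R^3$ in~\cite{D2020,DL2025}. An exponential-type bound in terms of the energy was proven for that equation in~\cite{Tao2006}.

For Theorem~\ref{thm:Full} we observe that the angular randomization gives enough spatial decay to apply the method of~\cite{DLM2020,DLM2019}, which combines the classical Morawetz estimate with local energy decay. At $s=0$ the forcing need not be bounded. We deal with this by an argument of Yudovich type, as Burq and Tzvetkov~\cite{BT2014} did for a subcritical equation. In the critical case this argument requires a polynomial bound for the scattering norm, which our estimate provides.

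For Theorem~\ref{thm:Wiener} no spatial decay is available. Here the interaction Morawetz estimate reduces the energy increment to an integral $\iint|F|^2\nu$, where the weight $\nu$ depends on $v$ but always obeys a two-dimensional ball condition in space-time. We estimate this integral using the fractal $L^2$ estimate of Du and Zhang~\cite{DZ2019}. Finally, Theorem~\ref{thm:Failure} results from the self-interaction of single wave packets. The importance of these packets for the problem was pointed out in~\cite{Br2021}.

Section~\ref{sec:Prelim} contains the deterministic estimates for free waves and Section~\ref{sec:Prob} the probabilistic ones. We derive the interaction Morawetz estimate in Section~\ref{sec:Morawetz}. Theorems~\ref{thm:Full} and~\ref{thm:Wiener} are proven in Section~\ref{sec:Scattering} and Theorem~\ref{thm:Failure} in Section~\ref{sec:Failure}.

\section{Notation and preliminaries}
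\label{sec:Prelim}

The notation $A\lesssim B$ stands for $A\leq CB$, and subscripts indicate dependencies of $C$. By $B_R$ we denote a ball of radius $R$ with arbitrary center. The letter $Q$ is reserved for lattice unit cubes in space-time.

\subsection*{Null directions}
For $\theta\in S^3$ let $L_\theta=\partial_t+\theta\cdot\nabla$. We set $\Sigma=\{\pm e_1,\ldots,\pm e_4\}$. Any seven of the eight vectors $(1,\sigma)$, $\sigma\in\Sigma$, span $\R^{1+4}$, so that
\begin{equation}
\label{eq:Span}
|\nabla_{t,x}v|\lesssim\sum_{\sigma\in\Sigma\setminus\{\sigma_0\}}|L_\sigma v|\qquad\text{for every }\sigma_0\in\Sigma.
\end{equation}
We partition $\Z^4\setminus\{0\}$ into sets $Z_{\sigma_0}$, $\sigma_0\in\Sigma$, by assigning to $j$ an element of $\Sigma$ closest to $j/|j|$. Then
\begin{equation}
\label{eq:Transversal}
\big|j/|j|-\sigma\big|\geq\tfrac12\qquad\text{for }j\in Z_{\sigma_0}\text{ and }\sigma\in\Sigma\setminus\{\sigma_0\}.
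\end{equation}

\subsection*{Function spaces}
Besides the spaces $L^q_tL^r_x$ we use
\[
\|F\|_Y^4=\int_\R\sum_{i\in\Z^4}\|F(t)\|_{L^8(i+[0,1]^4)}^4\dd t,\qquad
A_F(t)=\sup_{\beta\in\N,\,\beta\geq40}\beta^{-\frac12}\|\langle x\rangle^{\frac12}F(t)\|_{L^\beta_x}.
\]

\subsection*{Deterministic estimates}
We recall from~\cite{KT1998} the Strichartz estimate
\begin{equation}
\label{eq:Strichartz}
\|\nabla_{t,x}v\|_{L^\infty_IL^2_x}+\|v\|_{L^3_IL^6_x}+\|v\|_{L^2_IL^8_x}\lesssim\|\nabla_{t,x}v(t_0)\|_{L^2}+\|(\partial_t^2-\Delta)v\|_{L^1_IL^2_x}
\end{equation}
for $t_0\in I$. We also need the standard local energy decay estimate
\begin{equation}
\label{eq:LED}
\|\langle x\rangle^{-\frac58}e^{-\imu t|\nabla|}g\|_{L^2_{t,x}}\lesssim\|g\|_{L^2},
\end{equation}
whose dual form follows from Plancherel's theorem in $t$ and the trace theorem on spheres.

Fix a real $\zeta\in C_c^\infty(B(0,3))$ with $\zeta=1$ on $B(0,2)$. For $N\geq8$ and $\theta\in S^3$ let $\cU(t)$ be the multiplier with symbol $e^{-\imu t|\xi|}\zeta(\xi-N\theta)$. The improved dispersive estimate of Klainerman and Tataru~\cite[(A.66)]{KlTa1999} gives
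\begin{equation}
\label{eq:Dispersive}
\|\cU(t)\cU(t')^*\|_{L^1\to L^\infty}\lesssim\langle(t-t')/N\rangle^{-\frac32}.
\end{equation}
By~\cite{KT1998} and Bernstein's inequality it implies
\begin{equation}
\label{eq:UnitStrichartz}
\|\cU(t)g\|_{L^3_tL^6_x}\lesssim N^{\frac13}\|g\|_{L^2},\qquad\|\cU(t)g\|_{L^4_{t,x}}\lesssim N^{\frac14}\|g\|_{L^2}.
\end{equation}
If a bounded function $u$ on $\R^n$, $n\leq5$, has Fourier support in a ball of radius $O(1)$, convolution with a modulated Schwartz function shows that
\begin{equation}
\label{eq:LocConst}
\sup_Q|u|^2\lesssim\sum_{a\in\Z^n}\langle a\rangle^{-10}\int_Q|u(\cdot+a)|^2.
\end{equation}

The case $n=3$, $\alpha=2$ of~\cite[Corollary~1.7]{DZ2019} reads as follows. Let $R\geq1$ and let $X\subseteq B(0,R)\subseteq\R^{1+3}$ be a union of lattice unit cubes, of which each ball of radius $r\geq1$ contains at most $\gamma r^2$. If $\supp\hat g\subseteq B(0,1)\subseteq\R^3$, then
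\begin{equation}
\label{eq:DZ}
\|e^{\imu\tau\Delta}g\|_{L^2(X)}^2\lesssim_\epsilon\gamma^{\frac12}R^{\frac12+\epsilon}\|g\|_{L^2}^2
\end{equation}
for all $\epsilon>0$. By rescaling, the same holds if $\supp\hat g\subseteq B(0,4)$. We need a weighted version.

\begin{lem}
\label{lem:DZ}
Let $0<\lambda\leq1$ and let $H\colon\R^{1+3}\to[0,\lambda]$ satisfy $\int_{B_r}H\lesssim r^2$ for all balls of radius $r\geq1$. If $R\geq1$ and $\supp\hat g\subseteq B(0,3)$, then
\[
\int_0^R\int_{\R^3}|e^{\imu\tau\Delta}g|^2H\dd z\dd\tau\lesssim_\epsilon\lambda^{\frac12}R^{\frac12+\epsilon}\|g\|_{L^2}^2.
\]
\end{lem}

\begin{proof}
We first restrict $z$ to a cube $D$ of side length $R$ and allow $\supp\hat g\subseteq B(0,4)$. Translates of $e^{\imu\tau\Delta}g$ are solutions of the same type, so by~\eqref{eq:LocConst} we may replace $H$ by its averages over the unit cubes. The cubes with average in $(\mu/2,\mu]$ satisfy the hypothesis of~\eqref{eq:DZ} with $\gamma\lesssim\mu^{-1}$. They contribute $O(\mu^{1/2}R^{1/2+\epsilon}\|g\|_{L^2}^2)$, and we sum over $\mu\in2^{-\N_0}\lambda$.

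Next we tile $\R^3$ by such cubes $D$. Let $P$ be a smooth multiplier whose symbol equals $1$ on $B(0,3)$ and is supported in $B(0,4)$. For $0\leq\tau\leq R$ the kernel of $e^{\imu\tau\Delta}P$ is $O(|z|^{-5})$ on $|z|\geq CR$ by non-stationary phase. If $D^*$ is a sufficiently large fixed dilate of $D$, we thus have
\[
|e^{\imu\tau\Delta}g|\leq|e^{\imu\tau\Delta}P(\one_{D^*}g)|+CR^{-1}\langle\cdot\rangle^{-4}\ast|g|\qquad\text{on }[0,R]\times D.
\]
We apply the first step to the first term, use $H\leq\lambda$ for the second, and sum over $D$.
\end{proof}

The following class of weights will be produced by the nonlinear equation.

\begin{de}
\label{def:Weight}
Let $\theta\in S^3$ and $K\geq1$. A function $\nu\colon\R^{1+4}\to[0,1]$ with a constant value $\nu_Q$ on each cube $Q$ is a \emph{$(\theta,K)$-weight} if
\begin{align}
\int_{B_R}\nu&\leq R^2,\label{eq:W1}\\
\int_{B_R\cap\{|x\cdot\theta-t-\ell|\leq1\}}\nu^{\frac32}&\leq KR^{\frac12},\label{eq:W2}\\
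\|\nu\|_{L^2(\R^{1+4})}&\leq K\label{eq:W3}
\end{align}
for all $\ell\in\R$ and all balls $B_R\subseteq\R^{1+4}$ with $R\geq1$.
\end{de}

\begin{prop}
\label{prop:Weighted}
Let $N\geq8$, $\theta\in S^3$, and let $\nu$ be a $(\theta,N^{7/8})$-weight. If $\supp\hat g\subseteq B(N\theta,2)$, then for all $\epsilon>0$
\[
\sum_Q\nu_Q\sup_Q|e^{-\imu t|\nabla|}g|^2\lesssim_\epsilon N^{\frac98+\epsilon}\|g\|_{L^2}^2.
\]
\end{prop}

\begin{proof}
For $0\leq\nu'\leq\nu$ let $\Gamma(\nu')$ be the best constant in $\iint|\cU(t)g|^2\nu'\leq\Gamma(\nu')\|g\|_{L^2}^2$. By~\eqref{eq:LocConst} it is enough to show $\Gamma(\nu)\lesssim_\epsilon N^{9/8+\epsilon}$. We use orthonormal coordinates $x=(x_1,z)$ in which $\theta=e_1$, and we set $\ell=x_1-t$ and $\tau=t/(2N)$. For $\eta=(\eta_1,\eta')\in B(0,3)$ we have
\begin{equation}
\label{eq:Phase}
|Ne_1+\eta|=N+\eta_1+\frac{|\eta'|^2}{2N}+\frac{r_N(\eta)}{N^2},
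\end{equation}
where $r_N$ and each of its derivatives are bounded uniformly in $N$.

\emph{Step 1: Short times.} Let $\nu'\leq\min\{\nu,\lambda\}$ with $\lambda\leq1$, and let $I$ be an interval of length $NR$ with $1\leq R\leq N$. We claim that
\begin{equation}
\label{eq:Short}
\int_I\int_{\R^4}|\cU(t)g|^2\nu'\dd x\dd t\lesssim_\epsilon N\lambda^{\frac12}R^{\frac12+\epsilon}\|g\|_{L^2}^2.
\end{equation}
After a translation we have $I=[0,NR]\subseteq[0,N^2]$. Expanding $e^{-\imu tN^{-2}r_N}$ in its power series, we obtain from~\eqref{eq:Phase}
\[
|\cU(t)g(x)|\leq\sum_{n=0}^\infty\frac1{n!}\big|(e^{\imu\tau\Delta_z}g_n)(\ell,z)\big|,
\]
where $\supp\hat g_n\subseteq B(0,3)$ and $\|g_n\|_{L^2}\leq C^{n+1}\|g\|_{L^2}$. For fixed $\ell$ put $H(\tau,z)=\nu'(2N\tau,\ell+2N\tau,z)$. The value of $\nu$ at a point is at most its integral over the ball of radius $3$ around this point. For $r\geq1$, the integral $\int_{B_r}H$ is therefore bounded by $CN^{-1}$ times the integral of $\nu$ over a tube of length $O(Nr)$ and width $O(r)$. This tube is covered by $O(N)$ balls of radius $r$, so that $\int_{B_r}H\lesssim r^2$ by~\eqref{eq:W1}. We apply Lemma~\ref{lem:DZ} to $g_n(\ell,\cdot)$, integrate in $\ell$, and sum in $n$. Since $\mathrm{d}t\dd x=2N\dd\tau\dd\ell\dd z$, this gives~\eqref{eq:Short}.

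\emph{Step 2: Intermediate times.} Let $\mathcal K(t-t',\cdot)$ be the convolution kernel of $\cU(t)\cU(t')^*$. By~\eqref{eq:Phase}, we have $|\mathcal K(t,x)|=|(e^{\imu\tau\Delta_z}k_t)(\ell,z)|$, where $\{k_t\colon|t|\leq N^2\}$ is bounded in the Schwartz space uniformly in $N$. The explicit formula for $e^{\imu\tau\Delta_z}$ then yields
\[
|\mathcal K(t,x)|\lesssim(N/|t|)^{\frac32}\langle x_1-t\rangle^{-10}\langle Nz/t\rangle^{-10}\qquad\text{for }N\leq|t|\leq N^2.
\]
Let $\nu_\lambda=\nu\one_{\{\lambda/2<\nu\leq\lambda\}}$, so that $\nu_\lambda\lesssim\lambda^{-1/2}\nu^{3/2}$. We decompose dyadically in $|t-t'|\sim T$ and in $\langle(z-z')/T\rangle$, and apply~\eqref{eq:W2} on each unit slab. This gives
\begin{align}
\sup_{t,x}\int_{NR\leq|t-t'|\leq N^2}\int_{\R^4}|\mathcal K(t-t',x-x')|\,\nu_\lambda(t',x')\dd x'\dd t'
&\lesssim\sum_{T\gtrsim NR}\Big(\frac NT\Big)^{\frac32}\lambda^{-\frac12}N^{\frac78}T^{\frac12}\nonumber\\
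&\lesssim\lambda^{-\frac12}N^{\frac{11}8}R^{-1}.\label{eq:Middle}
\end{align}

\emph{Step 3: Long times.} Let $\|G\|_{L^2_{t,x}}=1$ and $G'=(\nu')^{1/2}G$. Interpolating~\eqref{eq:Dispersive} with the $L^2$ bound, we see that $\cU(t)\cU(t')^*$ maps $L^{4/3}$ to $L^4$ with norm $O((N/|t-t'|)^{3/4})$. The $L^2$-norm of $(N/|t|)^{3/4}$ over $|t|\geq N^2$ is $O(N^{1/4})$. The inequalities of Young and H\"older and~\eqref{eq:W3} thus imply
\begin{equation}
\label{eq:Long}
\iint_{|t-t'|\geq N^2}|\langle\cU(t)\cU(t')^*G'(t'),G'(t)\rangle|\dd t\dd t'\lesssim N^{\frac14}\|G'\|_{L^{4/3}_{t,x}}^2\leq N^{\frac14}\|\nu\|_{L^2}\leq N^{\frac98}.
\end{equation}

\emph{Step 4: Conclusion.} By duality, $\Gamma(\nu')$ is the supremum of $\|\int\cU(t)^*G'(t)\dd t\|_{L^2}^2$ over all compactly supported $G$ as in Step~3. We split $\R$ into intervals of length $NR$ and expand the square. Pairs of equal or adjacent intervals are controlled by the dual of~\eqref{eq:Short}. For all other pairs we have $|t-t'|\geq NR$. There we use~\eqref{eq:Long} if $|t-t'|\geq N^2$, and otherwise~\eqref{eq:Middle} together with
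\[
2|G'(t,x)||G'(t',x')|\leq|G(t,x)|^2\nu'(t',x')+|G(t',x')|^2\nu'(t,x).
\]
For dyadic $\lambda\in[N^{-3/4},1]$ we choose $R=N^{1/4}/\lambda\leq N$ and arrive at
\[
\Gamma(\nu_\lambda)\lesssim_\epsilon N\lambda^{\frac12}R^{\frac12+\epsilon}+\lambda^{-\frac12}N^{\frac{11}8}R^{-1}+N^{\frac98}\lesssim N^{\frac98+\epsilon}.
\]
The remaining part of $\nu$ is bounded by $N^{-3/4}$. For this part we take $R=N$. Step~2 is then not needed and we obtain the same bound. Adding these $O(\log N)$ contributions finishes the proof.
\end{proof}

\section{Probabilistic estimates}
\label{sec:Prob}

For each of our families of coefficients, Khintchine's inequality~\cite[Lemma~3.1]{BT2008} states that
\begin{equation}
\label{eq:Khintchine}
\Big\|\sum_nc_nX_n\Big\|_{L^\beta_\om}\lesssim\sqrt\beta\,\|c\|_{l^2}\qquad\text{for }2\leq\beta<\infty.
\end{equation}
We apply it to finite sums and pass to the limit by Fatou's lemma without further comment. Since the data are real, we can write
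\begin{equation}
\label{eq:HalfWave}
S(t)(u_0,u_1)=\Re\,e^{-\imu t|\nabla|}(u_0+\imu|\nabla|^{-1}u_1).
\end{equation}
We begin with the randomization~\eqref{eq:RandFull}, for which no derivatives are lost.

\begin{prop}
\label{prop:ProbFull}
Let $(f_0,f_1)\in L^2\times H^{-1}$ and $F=S(t)(P_{>1}f_0^\om,P_{>1}f_1^\om)$. Then
\[
\EE\big(\|F\|_{L^3_tL^6_x}+\|F\|_{L^3_tL^{12}_x}+\|F\|_Y+\|A_F\|_{L^2_t}\big)\lesssim\|(f_0,f_1)\|_{L^2\times H^{-1}}.
\]
\end{prop}

\begin{proof}
By~\eqref{eq:HalfWave} it suffices to treat $G=e^{-\imu t|\nabla|}|\nabla|^{-a}P_{>1}f^\om$, where $a\in\{0,1\}$ and $\|f\|_{H^{-a}}=1$. For $\alpha=(M,i,k,l)$ set $g_\alpha(t)=e^{-\imu t|\nabla|}|\nabla|^{-a}P_{>1}f^M_{i,k,l}$. Radial multipliers preserve the mutually orthogonal spaces of functions of the form $d(r)b_{k,l}(\theta)$, see~\cite[Chapter~IV, Theorem~3.10]{SW71}. Hence $g_\alpha(t)$ is of this form, and
\begin{equation}
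\label{eq:SquareSum}
\sum_\alpha\|g_\alpha(t)\|_{L^2}^2=\sum_{M,i}\big\||\nabla|^{-a}P_{>1}P_M(\ph_if)\big\|_{L^2}^2\lesssim\sum_i\|\ph_if\|_{H^{-a}}^2\lesssim1.
\end{equation}
The last step is dual to $\|\sum_i\ph_ih_i\|_{H^a}^2\lesssim\sum_i\|h_i\|_{H^a}^2$. We define
\[
\Phi(t)^2=\sum_\alpha\langle\cdot\rangle^{-10}\ast|g_\alpha(t)|^2,\qquad
\eta(t)^2=\sum_\alpha\|\langle x\rangle^{-\frac58}g_\alpha(t)\|_{L^2}^2.
\]
By~\eqref{eq:SquareSum} and~\eqref{eq:LED}, the norms $\|\Phi\|_{L^\infty_tL^2_x}$, $\|\eta\|_{L^\infty}$, and $\|\eta\|_{L^2}$ are $O(1)$. The pointwise bound $\sum_j|\Pi_jg|^2\lesssim|\check\psi|\ast|g|^2$ from the proof of~\cite[Lemma~2.8]{KMV2019} and~\eqref{eq:Khintchine} give
\begin{equation}
\label{eq:Pointwise}
\|G(t,x)\|_{L^\beta_\om}\lesssim\sqrt\beta\,\Phi(t,x).
\end{equation}

The radial projection of $B(x,1)$ to $S^3$ has measure $O(\langle x\rangle^{-3})$. By H\"older's inequality and~\eqref{eq:GoodFrame} with $q=12$, the integral of $b_{k,l}^2$ over this set is $O(\langle x\rangle^{-5/2})$. Consequently,
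\[
\int_{B(x,1)}|g_\alpha(t)|^2\lesssim\langle x\rangle^{-\frac52}\int_{||x'|-|x||\leq1}|g_\alpha(t,x')|^2\dd x'\lesssim\langle x\rangle^{-\frac54}\|\langle\cdot\rangle^{-\frac58}g_\alpha(t)\|_{L^2}^2.
\]
Summing in $\alpha$ and convolving, we infer
\begin{equation}
\label{eq:PhiDecay}
\Phi(t,x)\lesssim\langle x\rangle^{-\frac58}\eta(t).
\end{equation}
Interpolation with the $L^2_x$ bound yields $\|\Phi(t)\|_{L^6}^3+\|\Phi(t)\|_{L^{12}}^3+\|\Phi(t)\|_{L^4}^4\lesssim\eta(t)^2$. The values of $\Phi(t)$ on a unit cube are comparable, so that $\|\Phi\|_Y\lesssim\|\Phi\|_{L^4_{t,x}}$. The first three estimates now follow from~\eqref{eq:Pointwise} with $\beta=12$ and Minkowski's inequality.

The norms $\|\langle x\rangle^{-1/8}\|_{L^\beta}$ are bounded for $\beta\geq40$. Hence~\eqref{eq:Pointwise} and~\eqref{eq:PhiDecay} imply $\EE\|\langle x\rangle^{1/2}G(t)\|_{L^\beta}^\beta\leq(C\sqrt\beta\,\eta(t))^\beta$. By Chebyshev's inequality,
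\[
\PP\big(A_G(t)>C\lambda\eta(t)\big)\leq\sum_{\beta\geq40}\lambda^{-\beta}\leq2\lambda^{-40}\qquad\text{for }\lambda\geq2.
\]
Thus $\EE A_G(t)^2\lesssim\eta(t)^2$, and it remains to integrate in time.
\end{proof}

\begin{rem}
\label{rem:Independence}
Suppose that the coefficients are only independent for each fixed $M$, and that $(f_0,f_1)\in H^s\times H^{s-1}$ with $0<s<1$. The proof applies to each $M\geq1$ separately and gives the bound $CM^{-s}\|(f_0,f_1)\|_{H^s\times H^{s-1}}$. This can be summed by the triangle inequality.
\end{rem}

We turn to the Wiener randomization. Let $(X_j^0)$ and $(X_j^1)$ be the coefficients used for $f_0$ and $f_1$. For dyadic $N\geq8$ and $\sigma_0\in\Sigma$ we set
\[
u_j^0=e^{-\imu t|\nabla|}\Pi_jf_0,\quad u_j^1=\imu e^{-\imu t|\nabla|}|\nabla|^{-1}\Pi_jf_1,\quad
G_{N,\sigma_0}=\sum_{\substack{j\in Z_{\sigma_0}\\N\leq|j|<2N}}\sum_{a=0}^1X_j^au_j^a.
\]
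We further write $\tilde f^\om_{a,<N}=\sum_{|j|<N}X_j^a\Pi_jf_a$. The weight in the next statement will depend on $\om$, so it is essential that the exceptional set does not depend on the weight.

\begin{prop}
\label{prop:ProbWiener}
Let $s=\frac9{16}+4\epsilon<1$ with $\epsilon>0$ and $(f_0,f_1)\in H^s\times H^{s-1}$. For almost every $\om$ there is $C_\om<\infty$ with the following properties.
\begin{enumerate}
\item $\sum_{N,\sigma_0}\big(\|G_{N,\sigma_0}\|_{L^3_tL^6_x}+\|G_{N,\sigma_0}\|_Y\big)\leq C_\om$.
\item For all dyadic $N\geq8$, the energy of $(\tilde f^\om_{0,<N},\tilde f^\om_{1,<N})$ is at most $C_\om N^{2-2s}$.
\item For all $N$ and $\sigma_0$, and every $\nu$ which is a $(j/|j|,N^{7/8})$-weight for all $j\in Z_{\sigma_0}$,
\[
\sum_Q\nu_Q\sup_Q|G_{N,\sigma_0}|^2\leq C_\om N^{-2\epsilon}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
Implicit constants may depend on $\epsilon$ and $(f_0,f_1)$. Fix $N$ and $\sigma_0$ and write $G=G_{N,\sigma_0}$. Let $c_Q=\sup_Q|G|$ and
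\[
\Phi_Q^2=\sum_{j,a}\sup_Q\big(|u_j^a|^2+N^{-2}|\nabla_{t,x}u_j^a|^2\big),
\]
where the sum has the same range as in the definition of $G$. The components of $N^{-1}\nabla_{t,x}u_j^a$ are half-waves with the same bounds on Fourier support and $L^2$-norm as $u_j^a$. Proposition~\ref{prop:Weighted} thus gives the first of the deterministic estimates
\begin{equation}
\label{eq:PhiQ}
\sum_Q\nu_Q\Phi_Q^2\lesssim N^{\frac98+\epsilon-2s}=N^{-7\epsilon},\qquad\|\Phi_Q\|_{l^4_Q}\lesssim N^{\frac14-s}
\end{equation}
for every $\nu$ as in~(3). The second follows from Minkowski's inequality, \eqref{eq:LocConst}, and~\eqref{eq:UnitStrichartz}.

Let $\beta>5$. Sobolev's embedding on subcubes of side length $N^{-1}$ and~\eqref{eq:Khintchine} yield
\[
\EE c_Q^\beta\lesssim_\beta N^5\,\EE\int_Q|G|^\beta+N^{-\beta}|\nabla_{t,x}G|^\beta\dd x\dd t\lesssim_\beta N^5\Phi_Q^\beta.
\]
For $d_Q=c_Q\one_{\{c_Q>N^\epsilon\Phi_Q\}}$ we deduce $\EE d_Q^4\lesssim_\beta N^{5-\epsilon(\beta-4)}\Phi_Q^4$. Taking $\beta$ large, we get $\EE\|d_Q\|_{l^4_Q}^4\lesssim N^{-5}$. Almost surely we therefore have $\|d_Q\|_{l^4_Q}\lesssim_\om N^{-1}$ for all $N$ and $\sigma_0$. Since $c_Q\leq N^\epsilon\Phi_Q+d_Q$, estimates~\eqref{eq:PhiQ} and~\eqref{eq:W3} imply
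\[
\sum_Q\nu_Qc_Q^2\lesssim N^{-5\epsilon}+\|\nu\|_{L^2}\|d_Q\|_{l^4_Q}^2\lesssim_\om N^{-2\epsilon},
\]
which is~(3). Moreover, $\|G\|_Y\leq\|c_Q\|_{l^4_Q}\lesssim_\om N^{1/4-s+\epsilon}$. By~\eqref{eq:Khintchine}, Minkowski's inequality, and~\eqref{eq:UnitStrichartz} we also have $\EE\|G\|_{L^3_tL^6_x}\lesssim N^{1/3-s}$. Both bounds are summable in $N$, so (1) follows.

The quadratic part of the energy in~(2) is at most
\[
CN^{2-2s}\sum_{j\in\Z^4}\sum_{a=0}^1|X_j^a|^2\|\Pi_jf_a\|_{H^{s-a}}^2,
\]
and the sum has finite expectation. Finally, \eqref{eq:Khintchine} and Bernstein's inequality give $\EE\|\tilde f^\om_{0,<2N}-\tilde f^\om_{0,<N}\|_{L^4}\lesssim N^{-s}$. Hence $\sup_N\|\tilde f^\om_{0,<N}\|_{L^4}$ is almost surely finite.
\end{proof}

\section{An interaction Morawetz estimate}
\label{sec:Morawetz}

We first recall the local theory for the forced equation from~\cite[Lemma~3.1]{DLM2020}.

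\begin{lem}
\label{lem:LWP}
Let $F\in L^3(\R,L^6)$. Then~\eqref{eq:Forced} has a unique solution with $(v,\partial_tv)\in C(I_*,\dot H^1\times L^2)$ and $v\in L^3_{\mathrm{loc}}(I_*,L^6)$ on a maximal interval $I_*=(T_-,T_+)$. If $v\in L^3([0,T_+),L^6)$, then $T_+=\infty$ and $v$ scatters to a free wave in $\dot H^1\times L^2$ as $t\to\infty$.
\end{lem}

Throughout this section, $F\in L^3_tL^6_x\cap Y$ is real-valued and $v$ is this solution. We write the equation as
\begin{equation}
\label{eq:DefN}
\partial_t^2v-\Delta v+v^3=\cN,\qquad\cN=v^3-(v+F)^3,
\end{equation}
and define the continuous, non-decreasing function
\begin{equation}
\label{eq:DefcE}
\cE(T)=2+\|F\|_{L^3_tL^6_x}^6+\|F\|_Y^4+E(v(0))+\int_0^T\int_{\R^4}|\cN||\nabla_{t,x}v|\dd x\dd t
\end{equation}
on $[0,T_+)$. Fix $T<T_+$ and put $\cE=\cE(T)$. We replace $F$ by $\one_{[0,T]}F$ and, using the deterministic theory, continue $v|_{[0,T]}$ to $\R$ by solutions of the unforced equation. Then~\eqref{eq:DefN} holds on $\R$, and $\partial_tE(v)=\int\cN\partial_tv\dd x$ shows that $\sup_\R E(v)\leq\cE$. All implicit constants in this section are absolute.

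For a direction $\theta\in S^3$ we write $x=y\theta+z$ with $y\in\R$ and $z\in\theta^\perp\simeq\R^3$. We set $w(t,x)=v(t,x+t\theta)$, so that $\partial_tw$ corresponds to $L_\theta v$. Integrating along the light rays, we define the functions
\begin{equation}
\label{eq:Densities}
m=\int_\R w^2\dd t,\quad\rho=\int_\R(\partial_tw)^2\dd t,\quad h=\int_\R w^4\dd t,\quad U(y,z)=\int_{\R^3}\frac{h(y,z')}{|z-z'|}\dd z'
\end{equation}
of $x=(y,z)$. The first two estimates below are variants of the classical flux and Morawetz estimates. The third one is the interaction estimate.

\begin{prop}
\label{prop:Morawetz}
For every $\theta\in S^3$ and almost every $y\in\R$ we have
\begin{equation}
\label{eq:Flux}
\int_\R\int_{\R^3}\big((\partial_tw)^2+|\nabla_zw|^2+w^4\big)(t,y,z)\dd z\dd t\lesssim\cE.
\end{equation}
Moreover,
\begin{equation}
\label{eq:Classical}
\int_\R\int_{\R^4}\frac{v^4}{|x|}\dd x\dd t\lesssim\cE,
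\end{equation}
and for every $\theta\in\Sigma$
\begin{equation}
\label{eq:Interaction}
\int_{\R^4}\rho\,(m+U)\dd x\lesssim\cE^2.
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: Reductions.} Let $\chi\in C_c^\infty(\R)$ with $0\leq\chi\leq1$ and $\|\chi'\|_{L^1}\leq2$. By monotone convergence it suffices to prove the estimates with $\mathrm{d}t$ replaced by $\chi(t)\dd t$, also in~\eqref{eq:Densities}. We keep the notation $m,\rho,h,U$ for the modified functions.

We approximate the data of $v$ in $\dot H^1\times L^2$ and $(\partial_t^2-\Delta)v$ in $L^1_tL^2_x$ by test functions and solve the linear wave equation. By~\eqref{eq:Strichartz}, this yields smooth functions $v_n$, compactly supported in $x$ on bounded time intervals, which converge to $v$ in the energy norm and in $L^3_tL^6_x$. They satisfy
\[
\partial_t^2v_n-\Delta v_n+v_n^3=v_n^3-(v_n+F)^3+\delta_n,\qquad\|\delta_n\|_{L^1_tL^2_x}\to0,
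\]
and the right-hand side converges to $\cN$ in $L^1_tL^2_x$. All three estimates pass to the limit along a subsequence by Fatou's lemma. We may thus assume that $v$ is smooth with such supports, and that $\cN:=\partial_t^2v-\Delta v+v^3$ equals $v^3-(v+F)^3+\delta$, where
\begin{equation}
\label{eq:Smooth}
\sup_\R E(v)+\iint|\cN||\nabla_{t,x}v|\dd x\dd t+\|\delta\|_{L^1_tL^2_x}^2\lesssim\cE.
\end{equation}
When they appear together with $w$, the functions $\cN$, $F$, and $\delta$ are evaluated at $(t,x+t\theta)$. Subscripts of $w$ denote derivatives. The indices $j,k\in\{1,2,3\}$ refer to $z$ and are summed when repeated.

\emph{Step 2: The flux.} Let $\mathsf e$ be the energy density of $v$ and $\mathsf f=\frac12w_t^2+\frac12|\nabla_zw|^2+\frac14w^4$. From $\partial_t\mathsf e=\operatorname{div}(\partial_tv\nabla v)+\cN\partial_tv$ we get
\[
\frac{\mathrm d}{\mathrm dt}\int_{x\cdot\theta>y+t}\mathsf e\dd x=-\int_{\R^3}\mathsf f(t,y,z)\dd z+\int_{x\cdot\theta>y+t}\cN\partial_tv\dd x.
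\]
Integrating against $\chi$ and using~\eqref{eq:Smooth}, we obtain~\eqref{eq:Flux}.

\emph{Step 3: Conservation laws.} From now on let $\theta\in\Sigma$. The function $w$ solves
\[
w_{tt}-2w_{ty}-\Delta_zw+w^3=\cN.
\]
Put $\Lambda=\frac12w_t^2-w_tw_y-\frac12|\nabla_zw|^2-\frac14w^4$. Multiplying the equation by $w_t$, $w_j$, and $w$, respectively, we find
\begin{align*}
\partial_y(w_t^2)+\partial_k(w_tw_k)&=\partial_t\mathsf f-\cN w_t,\\
\partial_y(w_tw_j)+\partial_k(w_jw_k)+\partial_j\Lambda&=\partial_t\big((w_t-w_y)w_j\big)-\cN w_j,\\
\Lambda&=\tfrac14\big(w^4-\Delta_z(w^2)\big)+\tfrac12\partial_t\big((w_t-2w_y)w\big)-\tfrac12\cN w.
\end{align*}
We integrate these identities against $\chi(t)\dd t$. With $\sJ_j=\int\chi w_tw_j\dd t$ and $\sT_{jk}=\int\chi w_jw_k\dd t$, the result is
\begin{align}
\partial_y\rho+\partial_k\sJ_k&=r_0,\label{eq:Mass}\\
\partial_y\sJ_j+\partial_k\sT_{jk}+\tfrac14\partial_j(h-\Delta_zm)&=r_j+\partial_jr_*,\label{eq:Momentum}
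\end{align}
where
\begin{gather*}
r_0=-\int(\chi'\mathsf f+\chi\cN w_t)\dd t,\qquad r_j=-\int\big(\chi'(w_t-w_y)+\chi\cN\big)w_j\dd t,\\
r_*=\frac12\int\big(\chi'(w_t-2w_y)+\chi\cN\big)w\dd t.
\end{gather*}
All these functions belong to $C_c^\infty(\R^4)$, and $\|r_0\|_{L^1}+\|r_j\|_{L^1}\lesssim\cE$ by~\eqref{eq:Smooth}.

\emph{Step 4: One center.} Let $a(z)=|z|$, with derivatives $a_j$ and $a_{jk}$, and define
\[
\cM(y,z')=\int_{\R^3}a_j(z-z')\sJ_j(y,z)\dd z.
\]
This function vanishes for large $|y|$, and $|\cM|\lesssim\cE$ by~\eqref{eq:Flux}. On $\R^3$ we have $\Delta a=2/|z|$ and $-\Delta^2a=8\pi\delta_0$. Therefore~\eqref{eq:Momentum} gives
\begin{align*}
\partial_y\cM(y,z')&=\int a_{jk}(z-z')\sT_{jk}\dd z+\frac12U(y,z')+2\pi m(y,z')\\
&\qquad+\int\Big(a_j(z-z')r_j-\frac{2r_*}{|z-z'|}\Big)\dd z.
\end{align*}
To treat $r_*$, we note that Young's inequality implies
\[
-\cN w=\big((w+F)^3-w^3\big)w-\delta w\geq-\tfrac14w^4-CF^4-|\delta||w|.
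\]
The first term on the right costs $\frac14U$. For the terms containing $\delta$ or $\chi'$ we use Hardy's inequality $\|w/|z-z'|\|_{L^2_z}\leq2\|\nabla_zw\|_{L^2_z}$. We arrive at
\begin{equation}
\label{eq:OneCenter}
\partial_y\cM(y,z')\geq\int a_{jk}(z-z')\sT_{jk}(y,z)\dd z+\frac14U(y,z')+2\pi m(y,z')-Cb(y),
\end{equation}
where
\begin{align*}
b(y)&=\sum_{j=1}^3\|r_j\|_{L^1_z}+\int\Big(|\chi'|\|\nabla_{t,x}w\|_{L^2_z}^2+\|\delta\|_{L^2_z}\|\nabla_zw\|_{L^2_z}\Big)\dd t\\
&\qquad+\int\sup_{z'}\int\frac{F^4}{|z-z'|}\dd z\dd t.
\end{align*}
The $L^2$-norm of $|z-z'|^{-1}$ over a unit cube in $\R^3$ is uniformly bounded. The supremum in the last term is hence at most $C\sum_{i\in\Z^3}\|F\|_{L^8_z(i+[0,1]^3)}^4$. By H\"older's inequality on unit intervals, the integral of this sum in $y$ and $t$ is $O(\|F\|_Y^4)$. Together with~\eqref{eq:Smooth} we obtain $\|b\|_{L^1}\lesssim\cE$.

The matrices $(a_{jk})$ and $(\sT_{jk})$ are positive semidefinite. Integrating~\eqref{eq:OneCenter} with $z'=0$ thus yields $\int U(y,0)\dd y\lesssim\cE$. As $|z|\leq|x|$, this proves~\eqref{eq:Classical}.

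\emph{Step 5: Interaction.} By~\eqref{eq:Mass} and an integration by parts,
\begin{align*}
\frac{\mathrm d}{\mathrm dy}\int\cM\rho\dd z'&=\int\rho\,\partial_y\cM\dd z'+\int\cM r_0\dd z'\\
&\qquad-\iint a_{jk}(z-z')\sJ_j(y,z)\sJ_k(y,z')\dd z\dd z'.
\end{align*}
For a positive semidefinite matrix $A$, the Cauchy--Schwarz inequality in $t$ gives $|A^{1/2}\sJ|^2\leq\rho A_{jk}\sT_{jk}$. Suppressing $y$, we infer
\[
a_{jk}(z-z')\sJ_j(z)\sJ_k(z')\leq\tfrac12a_{jk}(z-z')\big(\sT_{jk}(z)\rho(z')+\sT_{jk}(z')\rho(z)\big).
\]
Since $a_{jk}$ is even, the double integral above is dominated by the contribution of the first term in~\eqref{eq:OneCenter} to $\int\rho\,\partial_y\cM\dd z'$. We integrate in $y$ and use~\eqref{eq:Flux} to conclude
\[
\int_{\R^4}\rho\Big(\frac14U+2\pi m\Big)\dd x\leq C\|b\|_{L^1}\sup_y\|\rho\|_{L^1_z}+\|\cM\|_{L^\infty}\|r_0\|_{L^1}\lesssim\cE^2.\qedhere
\]
\end{proof}

Let $\theta\in\Sigma$. By~\eqref{eq:Flux}, the functions $\rho$, $h$, and $U$ are finite almost everywhere. So is $m$: where $\rho>0$ this follows from~\eqref{eq:Interaction}, and where $\rho=0$ and $h<\infty$ the function $w(\cdot,x)$ vanishes. Thus $w(\cdot,x)\in H^1(\R)$ and
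\begin{equation}
\label{eq:SupLine}
\sup_{t\in\R}w(t,x)^2\leq\big(m(x)\rho(x)\big)^{\frac12}\qquad\text{for almost every }x.
\end{equation}

\begin{cor}
\label{cor:Polynomial}
We have $\|v\|_{L^5_{t,x}}\lesssim\cE^{1/2}$ and $\|v\|_{L^3_tL^6_x}\lesssim\cE^{7/6}$. In particular, if the function~\eqref{eq:DefcE} is bounded on $[0,T_+)$, then $T_+=\infty$ and the solution of~\eqref{eq:Forced} belongs to $L^3([0,\infty),L^6)$ and scatters forward in time.
\end{cor}

\begin{proof}
By~\eqref{eq:SupLine} and~\eqref{eq:Interaction}, we have $\|\sup_t|v(t,x+t\sigma)|\|_{L^4_x}\lesssim\cE^{1/2}$ for all $\sigma\in\Sigma$. Choose five linearly independent vectors $(1,\sigma)$. At each point, $|v|^5$ is bounded by the product of the suprema of $|v|$ along the five corresponding lines. The Loomis--Whitney inequality in $\R^5$ gives the first estimate.

For a small constant $c>0$ we can now split $\R$ into $O(\cE^3)$ intervals $I$ with $\|v\|_{L^5_{I,x}}^5\leq c\,\cE^{-1/2}$. On each of them H\"older's inequality and~\eqref{eq:Strichartz} yield
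\[
\|v\|_{L^3_IL^6_x}^3\leq\|v\|_{L^5_{I,x}}^{\frac53}\|v\|_{L^2_IL^8_x}^{\frac43}\lesssim c^{\frac13}\cE^{-\frac16}\big(\cE^{\frac12}+\|v\|_{L^3_IL^6_x}^3\big)^{\frac43}.
\]
A continuity argument shows $\|v\|_{L^3_IL^6_x}^3\leq\cE^{1/2}$, and summation gives the second estimate. The last assertion follows from Lemma~\ref{lem:LWP}.
\end{proof}

The summand $2$ in~\eqref{eq:DefcE} was not used for the $L^5$ bound, so the case $F=0$ gives~\eqref{eq:L5Intro}. We next extract from~\eqref{eq:Interaction} the weights of Definition~\ref{def:Weight}.

\begin{prop}
\label{prop:Weight}
For each $\sigma\in\Sigma$ there is a function $\nu$ which is a $(\theta,\cE)$-weight for all $\theta\in S^3$ with $|\theta-\sigma|\geq\frac12$, and which satisfies
\begin{equation}
\label{eq:Increment}
\iint|G|\,v^2|L_\sigma v|\dd x\dd t\lesssim\cE\Big(\sum_Q\nu_Q\sup_Q|G|^2\Big)^{\frac12}
\end{equation}
for all continuous functions $G$ on $\R^{1+4}$.
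\end{prop}

\begin{proof}
We use the coordinates $(y,z)$ and the functions~\eqref{eq:Densities} associated with the direction $\sigma$. For $D\subseteq\R^{1+4}$ we set
\[
W_D(x)=\frac1{m(x)+U(x)}\int_\R\one_D(t,x+t\sigma)\,w(t,x)^4\dd t,\qquad\nu_Q=\int_{\R^4}W_Q\dd x,
\]
with the convention $0/0=0$. The Cauchy--Schwarz inequality with weight $m+U$ and~\eqref{eq:Interaction} give~\eqref{eq:Increment}. It is enough to verify the conditions of Definition~\ref{def:Weight} up to absolute constants, since we may divide $\nu$ by such a constant. Each $W_Q$ is supported in a set of measure $O(1)$. If $D$ is a union of unit cubes, H\"older's inequality therefore shows
\begin{equation}
\label{eq:SumW}
\sum_{Q\subseteq D}\nu_Q^p\lesssim\int_{\R^4}\sum_{Q\subseteq D}W_Q^p\dd x\leq\int_{\R^4}W_D^p\dd x\qquad\text{for }1\leq p\leq2.
\end{equation}

\emph{Condition~\eqref{eq:W1}.} Let $D$ be the union of the cubes which meet $B_R$. Then $W_D\leq h/U$, and $W_D$ is supported in a set $\{|y-y_0|\leq CR,\ |z-z_0|\leq CR\}$. On this set
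\[
U(y,z)\geq\frac1{2CR}\int_{|z'-z_0|\leq CR}h(y,z')\dd z'.
\]
Hence $\int W_D\dd z\lesssim R$ for almost every $y$, and $\int W_D\dd x\lesssim R^2$. In particular, $\nu\lesssim1$.

\emph{Condition~\eqref{eq:W3}.} By~\eqref{eq:SupLine} we have $W_{\R^{1+4}}\leq h/m\leq(m\rho)^{1/2}$. We conclude by~\eqref{eq:SumW} and~\eqref{eq:Interaction}.

\emph{Condition~\eqref{eq:W2}.} We start from the Hardy-type inequality
\begin{equation}
\label{eq:Hardy}
\int_{\R^3}\frac hU(y,z)\,g(z)^2\dd z\leq\frac1{4\pi}\int_{\R^3}|\nabla g|^2\dd z,\qquad g\in\dot H^1(\R^3),
\end{equation}
which holds for almost every $y$. Indeed, the operator $(h/U)^{1/2}(-\Delta_z)^{-1}(h/U)^{1/2}$ has a non-negative symmetric kernel and maps $(hU)^{1/2}$ to $\frac1{4\pi}(hU)^{1/2}$. By Schur's test its norm on $L^2$ is at most $\frac1{4\pi}$, which is equivalent to~\eqref{eq:Hardy}.

Let $|\theta-\sigma|\geq\frac12$, so that $\kappa=1-\sigma\cdot\theta\geq\frac18$. The ray $t\mapsto(t,x+t\sigma)$ meets the null hyperplane $\{(t,x')\colon x'\cdot\theta-t=\ell\}$ at time $t_\ell(x)=(x\cdot\theta-\ell)/\kappa$. This parametrizes the hyperplane by $x\in\R^4$ in an affine and uniformly bi-Lipschitz way. The flux estimate~\eqref{eq:Flux} in the direction $\theta$ controls all derivatives of $v$ tangential to this hyperplane. For $g_\ell(x)=w(t_\ell(x),x)$ and almost every $\ell$ it thus gives
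\begin{equation}
\label{eq:Trace}
\int_{\R^4}|\nabla g_\ell|^2+g_\ell^4\dd x\lesssim\cE.
\end{equation}
In particular, $g_\ell(y,\cdot)\in\dot H^1(\R^3)$ for almost all $\ell$ and $y$.

Now let $D$ be the union of the cubes which meet $B_R\cap\{|x\cdot\theta-t-\ell_0|\leq1\}$, and put
\[
m_D(x)=\int_\R\one_D(t,x+t\sigma)\,w(t,x)^2\dd t\leq\frac1\kappa\int_{|\ell-\ell_0|\leq4}g_\ell(x)^2\dd\ell.
\]
From $W_D\leq h/U$, \eqref{eq:Hardy}, and~\eqref{eq:Trace} we get $\int W_Dm_D\dd x\lesssim\cE$. On the other hand, \eqref{eq:SupLine} and $m_D\leq m$ imply
\[
W_D\leq\frac{m_D}m(m\rho)^{\frac12}\leq(m_D\rho)^{\frac12}.
\]
Since $W_D$ is supported in a set $\{|y-y_0|\leq CR\}$, estimate~\eqref{eq:Flux} in the direction $\sigma$ yields
\[
\int W_D^{\frac32}\dd x\leq\Big(\int W_Dm_D\dd x\Big)^{\frac12}\Big(\int_{|y-y_0|\leq CR}\rho\dd x\Big)^{\frac12}\lesssim\cE R^{\frac12}.
\]
In view of~\eqref{eq:SumW}, this proves~\eqref{eq:W2}.
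\end{proof}

\section{Almost sure scattering}
\label{sec:Scattering}

We only consider positive times, since time reversal merely replaces $f_1$ by $-f_1$. Moving a free wave of finite energy between $F$ and $v$ affects neither the class~\eqref{eq:Class} nor the conclusions of the theorems, by~\eqref{eq:Strichartz}. Uniqueness thus follows from Lemma~\ref{lem:LWP}, and the frequency cutoff in the definition of $F$ is at our disposal. By Corollary~\ref{cor:Polynomial}, it remains to bound the function $\cE$ from~\eqref{eq:DefcE}. Since $|\cN|\lesssim|F|v^2+|F|^3$, we have
\begin{equation}
\label{eq:cEIncrement}
\cE(T)-\cE(T')\lesssim\int_{T'}^T\int_{\R^4}|F|v^2|\nabla_{t,x}v|\dd x\dd t+\|F\|_{L^3_tL^6_x}^3\cE(T)^{\frac12}
\end{equation}
for $0\leq T'\leq T<T_+$. The next statement is a variant of the scattering criterion of~\cite{DLM2020} which allows for unbounded $F$.

\begin{thm}
\label{thm:Forced}
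Let $F\in L^3_tL^6_x\cap L^3_tL^{12}_x\cap Y$ with $A_F\in L^2(\R)$. Then every solution of~\eqref{eq:Forced} exists for all $t\geq0$, belongs to $L^3([0,\infty),L^6)$, and scatters forward in time.
\end{thm}

\begin{proof}
Implicit constants may depend on $F$. Suppose that $\cE$ is unbounded on $[0,T_+)$. For large $n\in\N$ let $t_n$ be the first time with $\cE(t_n)=2^n$, and set $I_n=[t_{n-1},t_n]$. We take $\beta=40n$ and
\[
D=\big\{(t,x)\colon\langle x\rangle^{\frac12}|F(t,x)|>2\sqrt\beta\,A_F(t)\big\}.
\]
By Chebyshev's inequality, the time slices of $D$ have measure at most $2^{-\beta}$. Hence $\|\one_DF\|_{L^3_tL^6_x}\leq2^{-\beta/12}\|F\|_{L^3_tL^{12}_x}$, and Corollary~\ref{cor:Polynomial} with $T=t_n$ gives
\begin{align*}
\int_{I_n}\int\one_D|F|v^2|\nabla_{t,x}v|\dd x\dd t&\leq\|\one_DF\|_{L^3_tL^6_x}\|v\|_{L^3_{I_n}L^6_x}^2\|\nabla_{t,x}v\|_{L^\infty_{I_n}L^2_x}\\
&\lesssim2^{-\frac{10}3n}2^{\frac73n}2^{\frac12n}\leq1.
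\end{align*}
On the complement of $D$ we use~\eqref{eq:Classical} to estimate
\begin{align*}
\int_{I_n}\int\one_{D^c}|F|v^2|\nabla_{t,x}v|\dd x\dd t&\lesssim\sqrt n\,\|A_F\|_{L^2(I_n)}\big\||x|^{-\frac12}v^2\big\|_{L^2_{I_n}L^2_x}\|\nabla_{t,x}v\|_{L^\infty_{I_n}L^2_x}\\
&\lesssim\sqrt n\,\|A_F\|_{L^2(I_n)}2^n.
\end{align*}
Now~\eqref{eq:cEIncrement} yields $2^{n-1}\lesssim\sqrt n\,\|A_F\|_{L^2(I_n)}2^n+2^{n/2}$. Thus $\|A_F\|_{L^2(I_n)}^2\gtrsim1/n$ for all large $n$. The intervals $I_n$ have disjoint interiors, so this contradicts $A_F\in L^2(\R)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Full}]
Let $F=S(t)(P_{>1}f_0^\om,P_{>1}f_1^\om)$. Then $u$ solves~\eqref{eq:NLW} if and only if $u-F$ solves~\eqref{eq:Forced} with data $(P_{\leq1}f_0^\om,P_{\leq1}f_1^\om)$. These data almost surely have finite energy. By Proposition~\ref{prop:ProbFull}, the forcing almost surely satisfies the hypotheses of Theorem~\ref{thm:Forced}.
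\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Wiener}]
Write $s=\frac9{16}+4\epsilon$ and fix $\om$ as in Proposition~\ref{prop:ProbWiener}. For a large dyadic number $N_0$ we consider~\eqref{eq:Forced} with
\[
F=\sum_{N\geq N_0}\sum_{\sigma_0\in\Sigma}\Re\,G_{N,\sigma_0},\qquad(v(0),\partial_tv(0))=(\tilde f^\om_{0,<N_0},\tilde f^\om_{1,<N_0}).
\]
By~\eqref{eq:HalfWave}, $u=F+v$ is the solution with data $(\tilde f_0^\om,\tilde f_1^\om)$. All constants below are independent of $N_0$. Parts~(1) and~(2) of Proposition~\ref{prop:ProbWiener} give $\|F\|_{L^3_tL^6_x}+\|F\|_Y\leq C_\om$ and
\[
\cE(0)\lesssim_\om N_0^{2-2s}=N_0^{\frac78-8\epsilon}.
\]
In particular, $\cE(0)<N_0^{7/8}$ if $N_0$ is large.

Suppose that $\cE(T)=N_0^{7/8}$ for some $T<T_+$. Let $N\geq N_0$ and let $\sigma,\sigma_0\in\Sigma$ be distinct. By~\eqref{eq:Transversal}, the function $\nu$ which Proposition~\ref{prop:Weight} associates with $\sigma$ is a $(j/|j|,N^{7/8})$-weight for all $j\in Z_{\sigma_0}$. Estimate~\eqref{eq:Increment} and part~(3) of Proposition~\ref{prop:ProbWiener} therefore imply
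\[
\int_0^T\int|G_{N,\sigma_0}|\,v^2|L_\sigma v|\dd x\dd t\lesssim_\om N^{-\epsilon}N_0^{\frac78}.
\]
We sum over $\sigma$, $\sigma_0$, and $N$, and use~\eqref{eq:Span} and~\eqref{eq:cEIncrement}. This yields
\[
N_0^{\frac78}=\cE(T)\lesssim_\om N_0^{\frac78-8\epsilon}+N_0^{\frac78-\epsilon}+N_0^{\frac7{16}},
\]
which is false once $N_0$ is large enough in terms of $\om$. For such $N_0$, continuity shows that $\cE<N_0^{7/8}$ on $[0,T_+)$. Corollary~\ref{cor:Polynomial} completes the proof.
\end{proof}

\section{Failure of scattering for the Wiener randomization}
\label{sec:Failure}

A unit-scale wave packet of frequency $N$ and amplitude $N^{-s}$ stays coherent for a time of order $N$. Its cube then generates a wave of size about $N^{1-3s}$ in the energy norm. The following proof shows that a scattering solution cannot compensate for this effect.

\begin{proof}[Proof of Theorem~\ref{thm:Failure}]
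Let $\phi\neq0$ be a real Schwartz function with $\supp\hat\phi\subseteq B(0,\frac14)$. We set
\[
N_n=2^{2^{n^2}},\qquad a_n=2^{n^2}N_n^{-\frac13},\qquad f_0=\sum_{n\geq2}a_n\cos(N_nx_1)\phi.
\]
Then $f_0\in H^s$ for all $s<\frac13$. Write $a_nX_{N_ne_1}=b_ne^{\imu\vartheta_n}$ with $b_n\geq0$. The free evolution of $(\tilde f_0^\om,0)$ is
\[
F=\sum_nb_nG_n,\qquad G_n(t)=\cos(t|\nabla|)\big(\cos(N_nx_1+\vartheta_n)\phi\big).
\]
By the Paley--Zygmund inequality there is $c_0>0$ with $\PP(|X_j|\geq c_0)\geq c_0$ for all $j$. The Borel--Cantelli lemmas show that almost surely $b_n\lesssim_\om na_n$ for all $n$, while $b_n\geq c_0a_n$ for infinitely many $n$. We fix such an $\om$. All limits in $n$ are taken along this infinite set, on which $D_n:=b_n^3N_n\geq c_0^32^{3n^2}\to\infty$.

\emph{Step 1: The wave packets.} Bernstein's inequality and~\eqref{eq:UnitStrichartz} give
\begin{equation}
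\label{eq:PacketUpper}
\|G_n(t)\|_{L^2\cap L^6}+\|\partial_tG_n(t)\|_{\dot H^{-1}}\lesssim1,\qquad\|G_n\|_{L^3_tL^6_x}\lesssim N_n^{\frac13}.
\end{equation}
Consequently,
\begin{equation}
\label{eq:OtherPackets}
\|F-b_nG_n\|_{L^3_{[0,N_n]}L^6_x}\lesssim_\om\sum_{k<n}k2^{k^2}+\sum_{k>n}k2^{k^2}\Big(\frac{N_n}{N_k}\Big)^{\frac13}=o\big(D_n^{\frac13}\big).
\end{equation}
On the Fourier support of $G_n(t)$ we have $|\xi|=|\xi_1|+O(N_n^{-1})$. By Plancherel's theorem and Bernstein's inequality,
\[
\big\|G_n(t)-\tfrac12G_n(0,\cdot-te_1)-\tfrac12G_n(0,\cdot+te_1)\big\|_{L^4}\lesssim|t|/N_n.
\]
Moreover, $|G_n(0)|\leq|\phi|$ and $\|G_n(0)\|_{L^4}^4=\frac38\|\phi\|_{L^4}^4$. The two translates separate as $t$ grows. There are hence $T_1>0$ and $c_1\in(0,1)$, depending only on $\phi$, such that
\begin{equation}
\label{eq:PacketLower}
\|G_n(t)\|_{L^4}^4\geq c_1\qquad\text{for }T_1\leq t\leq c_1N_n.
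\end{equation}

\emph{Step 2: The nonlinear part.} Suppose that a solution $u=F+v$ in the class~\eqref{eq:Class} scatters as $t\to\infty$. Then $B=1+\sup_{t\geq0}\|\nabla_{t,x}v(t)\|_{L^2}$ is finite. Free waves of finite energy tend to zero in $L^4$, by density and dispersion, and so does $v(t)$. Given $\epsilon>0$, we choose $T_0\geq T_1$ with $\|v(t)\|_{L^4}\leq\epsilon$ for $t\geq T_0$.

On a compact interval $I\subseteq[T_0,\infty)$ with $\|F\|_{L^3_IL^6_x}\leq1$, H\"older's inequality and~\eqref{eq:Strichartz} give
\[
\|v\|_{L^3_IL^6_x}^3\leq\|v\|_{L^\infty_IL^4_x}\|v\|_{L^2_IL^8_x}^2\lesssim\epsilon\big(B+\|v\|_{L^3_IL^6_x}^3\big)^2.
\]
If $\epsilon B$ is small, a continuity argument yields $\|v\|_{L^3_IL^6_x}^3\lesssim\epsilon B^2$. By~\eqref{eq:PacketUpper} and~\eqref{eq:OtherPackets}, for large $n$ the interval $J_n=[T_0,c_1N_n]$ is a union of $O(D_n)$ such intervals. Using~\eqref{eq:OtherPackets} once more, we obtain
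\begin{equation}
\label{eq:Remainder}
\|u-b_nG_n\|_{L^3_{J_n}L^6_x}^3\leq\big(C\epsilon B^2+o(1)\big)D_n,
\end{equation}
where $C$ is independent of $\epsilon$ and $n$.

\emph{Step 3: Testing the equation.} Since $G_n$ is a free wave,
\[
\frac{\mathrm d}{\mathrm dt}\int_{\R^4}\big(v\,\partial_tG_n-G_n\,\partial_tv\big)\dd x=\int_{\R^4}u^3G_n\dd x.
\]
By~\eqref{eq:PacketUpper}, it follows that $|\int_{J_n}\int u^3G_n\dd x\dd t|\lesssim B$. On the other hand, Young's inequality gives the pointwise bound
\[
u^3G_n\geq\tfrac12b_n^3G_n^4-C|u-b_nG_n|^3|G_n|.
\]
We integrate it over $J_n\times\R^4$ and use~\eqref{eq:PacketLower}, \eqref{eq:Remainder}, and $\|G_n(t)\|_{L^2}\lesssim1$ to find
\[
\big(\tfrac12c_1^2-C\epsilon B^2-o(1)\big)D_n\lesssim B.
\]
For small $\epsilon$ this contradicts $D_n\to\infty$. As the solution is even in time, it does not scatter backward either.
\end{proof}

\begin{thebibliography}{99}

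\bibitem{BG1999} H.~Bahouri and P.~G\'erard. High frequency approximation of solutions to critical nonlinear wave equations. \emph{Amer. J. Math.} 121 (1999).

\bibitem{BOP2015} \'A.~B\'enyi, T.~Oh, and O.~Pocovnicu. Wiener randomization on unbounded domains and an application to almost sure well-posedness of NLS. In \emph{Excursions in Harmonic Analysis, Vol.~4}. Birkh\"auser, 2015.

\bibitem{B1996} J.~Bourgain. Invariant measures for the 2D-defocusing nonlinear Schr\"odinger equation. \emph{Comm. Math. Phys.} 176 (1996).

\bibitem{Br2020} B.~Bringmann. Almost-sure scattering for the radial energy-critical nonlinear wave equation in three dimensions. \emph{Anal. PDE} 13 (2020).

\bibitem{Br2021} B.~Bringmann. Almost sure scattering for the energy critical nonlinear wave equation. \emph{Amer. J. Math.} 143 (2021).

\bibitem{BK2021} N.~Burq and J.~Krieger. Randomization improved Strichartz estimates and global well-posedness for supercritical data. \emph{Ann. Inst. Fourier} 71 (2021).

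\bibitem{BL2013} N.~Burq and G.~Lebeau. Injections de Sobolev probabilistes et applications. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 46 (2013).

\bibitem{BT2008} N.~Burq and N.~Tzvetkov. Random data Cauchy theory for supercritical wave equations I: local theory. \emph{Invent. Math.} 173 (2008).

\bibitem{BT2014} N.~Burq and N.~Tzvetkov. Probabilistic well-posedness for the cubic wave equation. \emph{J. Eur. Math. Soc.} 16 (2014).

\bibitem{CCT2003} M.~Christ, J.~Colliander, and T.~Tao. Ill-posedness for nonlinear Schr\"odinger and wave equations. arXiv:math/0311048.

\bibitem{CKSTT2004} J.~Colliander, M.~Keel, G.~Staffilani, H.~Takaoka, and T.~Tao. Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\R^3$. \emph{Comm. Pure Appl. Math.} 57 (2004).

\bibitem{D2020} B.~Dodson. Spacetime integral bounds for the energy-critical nonlinear wave equation. arXiv:2010.07771.

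\bibitem{DL2025} B.~Dodson and S.~Looi. Quantitative scattering for the energy-critical wave equation on asymptotically flat spacetimes. arXiv:2509.12424.

\bibitem{DLM2019} B.~Dodson, J.~L\"uhrmann, and D.~Mendelson. Almost sure local well-posedness and scattering for the 4D cubic nonlinear Schr\"odinger equation. \emph{Adv. Math.} 347 (2019).

\bibitem{DLM2020} B.~Dodson, J.~L\"uhrmann, and D.~Mendelson. Almost sure scattering for the 4D energy-critical defocusing nonlinear wave equation with radial data. \emph{Amer. J. Math.} 142 (2020).

\bibitem{DZ2019} X.~Du and R.~Zhang. Sharp $L^2$ estimates of the Schr\"odinger maximal function in higher dimensions. \emph{Ann. of Math.} 189 (2019). arXiv:1805.02775.

\bibitem{KT1998} M.~Keel and T.~Tao. Endpoint Strichartz estimates. \emph{Amer. J. Math.} 120 (1998).

\bibitem{KMV2019} R.~Killip, J.~Murphy, and M.~Visan. Almost sure scattering for the energy-critical NLS with radial data below $H^1(\R^4)$. \emph{Comm. Partial Differential Equations} 44 (2019).

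\bibitem{KlTa1999} S.~Klainerman and D.~Tataru. On the optimal local regularity for Yang--Mills equations in $\R^{4+1}$. \emph{J. Amer. Math. Soc.} 12 (1999).

\bibitem{LM2014} J.~L\"uhrmann and D.~Mendelson. Random data Cauchy theory for nonlinear wave equations of power-type on $\R^3$. \emph{Comm. Partial Differential Equations} 39 (2014).

\bibitem{P2017} O.~Pocovnicu. Almost sure global well-posedness for the energy-critical defocusing nonlinear wave equation on $\R^d$, $d=4$ and $5$. \emph{J. Eur. Math. Soc.} 19 (2017).

\bibitem{SS1994} J.~Shatah and M.~Struwe. Well-posedness in the energy space for semilinear wave equations with critical growth. \emph{Internat. Math. Res. Notices} (1994).

\bibitem{SSW2021} J.~Shen, A.~Soffer, and Y.~Wu. Almost sure scattering for the nonradial energy-critical NLS with arbitrary regularity in 3D and 4D cases. arXiv:2111.11935.

\bibitem{Sp2022} M.~Spitz. On the almost sure scattering for the energy-critical cubic wave equation with supercritical data. arXiv:2202.05224.

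\bibitem{SW71} E.~M.~Stein and G.~Weiss. \emph{Introduction to Fourier Analysis on Euclidean Spaces}. Princeton University Press, 1971.

\bibitem{Tao2006} T.~Tao. Spacetime bounds for the energy-critical nonlinear wave equation in three spatial dimensions. \emph{Dyn. Partial Differ. Equ.} 3 (2006).

\end{thebibliography}

\end{document}
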